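\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bH}{\mathbb H}
\newcommand{\bU}{\mathbb U}
\newcommand{\CB}{\mathcal B}
\newcommand{\CD}{\mathcal D}
\newcommand{\CF}{\mathcal F}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\CR}{\mathcal R}
\newcommand{\CY}{\mathcal Y}
\newcommand{\fh}{\mathfrak h}
\newcommand{\va}{\mathsf a}
\newcommand{\vb}{\mathsf b}
\newcommand{\dd}{\mathrm d}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

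\title[Localization for the driven 1D Anderson model]{Localization for the Periodically Driven One-Dimensional Anderson Model\\ with Long-Range Interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Anderson localization in one dimension survives every bounded time-periodic driving of the potential and the hopping, provided the single-site distributions have bounded densities. The disorder may be arbitrarily weak, and the frequency and amplitude of the drive are arbitrary. The result holds for any finite number of particles with a pair interaction of arbitrary strength that decays like some power of the distance, Coulomb interaction included. For a fermion gas of small positive density $p$ with finite-range interaction, we deduce that the charge transported across a bond remains small for times longer than any power of $1/p$. We also show that a regularity assumption is needed: for Bernoulli potentials there is an explicit drive which produces purely absolutely continuous spectrum. The main new tool is an analytic continuation of a single potential value to an infinite barrier.
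\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Main Result in Brief}

Consider the driven Anderson model in $\ell^2(\Z)$,
\[
[H^{(1)}(t)\psi](n)=h_n(t)\psi(n+1)+\overline{h_{n-1}(t)}\,\psi(n-1)+\big(V_n+b_n(t)\big)\psi(n),
\]
and its $N$-particle version in $\ell^2(\Z^N)$,
\[
H(t)=\sum_{i=1}^N H^{(1)}_i(t)+\sum_{i<k}w(x_i,x_k;t),
\]
where $H_i^{(1)}$ acts on the coordinate $x_i$. We assume that the following hold for some $\Gamma\ge1$ and $T,\beta>0$.
\begin{itemize}
\item[(H1)] The $V_n$ are independent and have densities $\rho_n\le\Gamma$ supported in $[-\Gamma,\Gamma]$.
\item[(H2)] The functions $h_n:\R\to\C$ and $b_n:\R\to\R$ are deterministic, measurable, $T$-periodic, and bounded by $\Gamma$.
\item[(H3)] The interaction $w(m,n;t)=w(n,m;t)$ is real, deterministic, measurable and $T$-periodic in $t$, and $|w(m,n;t)|\le\Gamma(1+|m-n|)^{-\beta}$.
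\end{itemize}
We call the interaction \emph{short range} if $|w(m,n;t)|\le\Gamma e^{-\beta|m-n|}$. Let $U(t,s)$ be the propagator generated by $H(t)$. The symmetrized distance between two configurations is
\[
d(x,y)=\min_{\pi\in S_N}\max_i|x_i-y_{\pi(i)}|.
\]

\begin{theorem}[localization under periodic driving]\label{t:main}
Assume {\rm(H1)--(H3)} and let $N\ge1$. There are $C,c>0$ and $\zeta\in(0,1]$, depending only on $\Gamma,T,\beta,N$, such that
\begin{equation}\label{eq:main}
\E\Big(\sup_{t,s\in\R}|\langle\delta_x,U(t,s)\delta_y\rangle|\Big)\le Ce^{-c\,d(x,y)^\zeta}
\qquad\text{for all }x,y\in\Z^N.
\end{equation}
Almost surely, the monodromy operator $U(T,0)$ has pure point spectrum and an orthonormal basis of eigenfunctions obeying $|\psi(x)|\le C_\psi e^{-c|x|^\zeta}$. If $N=1$, or if the interaction is short range, then $\zeta=1$.
\end{theorem}

No parameter is assumed to be small or large. The theorem therefore covers weak disorder, slow and strong driving, and strong Coulomb interaction at the same time. To our knowledge it is new already for one particle.

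\subsection{Consequences and a Counterexample}

Since $H(t)$ commutes with permutations, the theorem applies to bosons and fermions. It also applies to an electric field $F(t)\sum_ix_i$ if $F$ is $T$-periodic and $\int_0^TF\in2\pi\Z$, since a gauge transformation turns such a field into periodic phases of the $h_n$. If $H$ does not depend on time, then $H$ itself has pure point spectrum.

Having the result for every $N$ allows us to pass to a positive density of particles. For spinless fermions on $\Lambda=[-L,L]$, put $\hat n_j=c_j^*c_j$ and
\[
\bH(t)=\sum_{j,j+1\in\Lambda}\big(h_j(t)c_j^*c_{j+1}+\mathrm{h.c.}\big)+\sum_{j\in\Lambda}(V_j+b_j(t))\hat n_j+\sum_{i<j}w(i,j;t)\hat n_i\hat n_j .
\]
This includes the XXZ chain in a random field. Let $\langle\cdot\rangle_p$ be the state in which the sites are occupied independently with probability $p$. It is invariant under the dynamics. Let $\CN=\sum_{j\le0}\hat n_j$, and let $\CN(t)$ be its Heisenberg evolution. Then $\CN(t)-\CN$ is the charge transported across the bond $\{0,1\}$.

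\begin{theorem}[slow transport at positive density]\label{t:gas}
Assume {\rm(H1)--(H3)}, and suppose $w(m,n;t)=0$ for $|m-n|>r_0$. There is a constant $C$, and for every $k\ge1$ there is $p_k>0$, such that for $0<p<p_k$,
\[
\limsup_{L\to\infty}\ \E\Big(\sup_{|t|\le p^{-k}}\big\langle(\CN(t)-\CN)^2\big\rangle_p\Big)\le Cp .
\]
\end{theorem}

Without driving and interaction, localization holds for every nontrivial compactly supported single-site distribution \cite{CKM,Buc}. With driving, this is false.

\begin{theorem}[delocalization for Bernoulli potentials]\label{t:bern}
For every $\lambda>0$ there are bounded, piecewise constant functions $h_n\ge0$ with a common period $T$ and $h_{n+2}=h_n$, such that the following holds for $N=1$ and $b_n=0$. For every $V\in\{0,\lambda\}^\Z$, the operator $U(T,0)$ has purely absolutely continuous spectrum, and $|\langle\delta_{2k},U(kT,0)\delta_0\rangle|=1$ for all $k\in\Z$.
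\end{theorem}

Our results have some limits. We obtain no useful bound on the localization length, and for power-law interactions our exponent $\zeta$ is smaller than one. Theorem~\ref{t:gas} makes no claim about infinite times at fixed density.

\subsection{Background and Context}

Localization at all energies for the static one-particle model was proved in \cite{KS} for regular distributions and in \cite{CKM} in general. Our starting point is the paper of Bucaj, Damanik, Fillman, Gerbuz, VandenBoom, Wang and Zhang \cite{Buc}, which derives it directly from F\"urstenberg's theorem and large deviations. The higher-dimensional problems listed in the introduction of \cite{Buc} are the subject of the recent preprints \cite{LLZ,OA1,OA2}. Here we ask how much of the one-dimensional phenomenon remains when there is no finite-dimensional transfer matrix. A drive couples infinitely many frequency channels, and each additional particle adds an infinite transverse direction.

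For driven systems, Soffer and Wang \cite{SW} and Bourgain and Wang \cite{BW} proved that localization at large disorder is stable under spatially localized periodic and quasi-periodic perturbations. Ducatez and Huveneers \cite{DuH} treated spatially extended periodic driving at strong disorder, for frequencies above a threshold. Unitary band matrices with random phases do have finite transfer matrices, and they are treated in \cite{HJS,Buc}.

For interacting particles, localization was established by Chulaevsky and Suhov \cite{CS} and by Aizenman and Warzel \cite{AW}. These works and their successors assume large disorder, low energy, or weak interaction; see \cite{Ek} for the last regime in one dimension. Fauser and Warzel \cite{FW} allow polynomially decaying interactions if the exponent is large compared with $N$. Decay in the symmetrized distance, rather than the Hausdorff distance, was obtained in \cite{CS2} for a restricted class of distributions. On the physics side, Shepelyansky \cite{Sh} predicted that at weak disorder two interacting particles travel much farther than one. At positive density we mention the strong-disorder work of Imbrie \cite{Imb}, the low-energy results of Elgart and Klein \cite{EK}, and the asymptotic localization theorem of De Roeck and Huveneers \cite{DRH}. Theorem~\ref{t:gas} is of the same type as the last of these, with the density as the only small parameter.

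\subsection{Strategy of the Proof}

In one dimension, any uniform decay of fractional moments of the Green function improves itself to exponential decay, as in \cite{ASFH}. The problem is to obtain some decay without a small parameter. An infinite value of $V_j$ would cut the chain, but the $V_j$ are bounded and may be tiny.

We reach the value $V_j=\infty$ through the complex plane. We inject a wave through a lossy port and consider the Hilbert transform of its intensity at a typical site $j$ of an interval of length $n$. For the true potential this transform is $O(1)$, by Boole's identity. It extends analytically in $V_j$ to a half-plane, where it is $O(\log n)$ by spectral averaging. Hence it is $o(\log n)$ inside the half-plane, and also at $V_j=\infty$. At that point the wave vanishes to the right of $j$, so there is no cancellation in the Hilbert transform. The intensity itself must therefore be small.

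This argument, given in Section~\ref{s:barrier}, replaces F\"urstenberg's theorem. Barriers that actually occur in the potential were used in \cite{SS,JM,JS}. The idea of leaving the support of the distribution is reminiscent of the use of Zariski closures in \cite{GM}.

Section~\ref{s:apriori} contains a priori estimates. Sections~\ref{s:split}--\ref{s:loc} prove Theorem~\ref{t:main} by induction on $N$. The outline of the induction, with its distinction between split and clustered configurations, follows \cite{AW}. Theorems~\ref{t:gas} and \ref{t:bern} are proved in Sections~\ref{s:gas} and \ref{s:bern}.

\section{Floquet Green Functions and A Priori Estimates}\label{s:apriori}

Constants $C,c>0$ depend only on $\Gamma,T,\beta,N$ unless stated otherwise. The letter $\Lambda$ always denotes a finite interval in $\Z$. For configurations we write
\[
|x-y|=\max_i|x_i-y_i|,\qquad x^+=\max_ix_i,\qquad x^-=\min_ix_i,\qquad \diam x=x^+-x^-,
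\]
and $\CR(x,m)=\{z\in\Lambda^N:|z-x|\le m\}$. We write $j\in x$ if some $x_i$ equals $j$. The operator $\hat n_j$ multiplies by the number of particles at $j$.

Let $\nu=2\pi/T$ and $\fh=L^2(\R/T\Z,\dd t/T)$, with orthonormal basis $e_l(t)=e^{il\nu t}$. Let $P_R$ be the projection onto the span of the $e_l$ with $|l|\le R$. For finite $\CD\subset\Z^N$, let $H_\CD(t)$ be the restriction of $H(t)$ to $\CD$, with propagator $U_\CD$. As in \cite{Ho}, we use the Floquet operator
\[
K_\CD=-i\partial_t+H_\CD(t)\quad\text{in }\ell^2(\CD)\otimes\fh,
\]
which is self-adjoint and has compact resolvent. For $E\in[0,\nu]$ put $G_\CD=(K_\CD-E)^{-1}$. All estimates will be uniform in $E$ and $\Lambda$, and a subscript $\Lambda$ stands for $\Lambda^N$.

The entries $G_\CD(x,y)=G_\CD(y,x)^*$ and $H(x,y)$ are operators in $\fh$. With $\|\cdot\|_2$ the Hilbert--Schmidt norm, we set
\[
g_\CD(x,y)=\E\,\|G_\CD(x,y)\|_2^{1/4}=g_\CD(y,x).
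\]
We extend $G_\CD$ by zero outside $\CD$. For $y\in\CD\subset\CD'$ we then have the resolvent identity
\begin{equation}\label{eq:res}
G_{\CD'}(x,y)=G_\CD(x,y)-\sum_{z\in\CD,\ z'\in\CD'\setminus\CD}G_{\CD'}(x,z')H(z',z)G_\CD(z,y).
\end{equation}
If $\chi$ is the indicator of a set $\CB\subset\CD\subset\CD'$ and $(K_{\CD'}-E)\psi=0$ on $\CB$, then
\begin{equation}\label{eq:cut}
(K_\CD-E)\chi\psi=[H_{\CD'},\chi]\psi\quad\text{on }\CD .
\end{equation}

Choose an orthonormal eigenbasis $\phi_k(0)$ of $U_\CD(T,0)$, with eigenvalues $e^{-i\lambda_kT}$, $\lambda_k\in[0,\nu)$. The \emph{Floquet modes} $\phi_k(t)=e^{i\lambda_kt}U_\CD(t,0)\phi_k(0)$ are periodic. The functions $e_l\phi_k$ form an orthonormal eigenbasis of $K_\CD$, with eigenvalues $\lambda_k+l\nu$. Writing $\phi_k(x)\in\fh$ for the $x$-component, we define
\[
Q_\CD(x,y)=\sup\sum_k\|\phi_k(x)\|_\infty\|\phi_k(y)\|_\infty ,
\]
where the supremum is over all eigenbases. This is an upper semicontinuous function of $V$.

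We have $\sum_k\|\phi_k(z)\|^2=1$ for each $z$, and $-i\partial_t\phi_k=(\lambda_k-H_\CD)\phi_k$. Thus the inequality $\|f\|_\infty^2\le C\|f\|(\|f\|+\|f'\|)$ gives, for every set $I$ of indices,
\begin{equation}\label{eq:sob}
\sum_{k\in I}\|\phi_k(x)\|_\infty^2\le C\Big(\sum_{k\in I}\|\phi_k(x)\|^2\Big)^{1/2}\le C .
\end{equation}
Expanding the propagator in Floquet modes, we get
\begin{equation}\label{eq:UQ}
\sup_{t,s}|\langle\delta_x,U_\CD(t,s)\delta_y\rangle|\le Q_\CD(x,y)\le C .
\end{equation}
Similarly, $G_\CD(x,y)=\sum_k\phi_k(x)(-i\partial_t+\lambda_k-E)^{-1}\overline{\phi_k(y)}$. Hence, for any choice of eigenbasis,
\begin{equation}\label{eq:GQ}
\|G_\CD(x,y)\|\le\|G_\CD\|\sum_k\|\phi_k(x)\|_\infty\|\phi_k(y)\|_\infty .
\end{equation}

Our first lemma is a Wegner estimate that requires no monotonicity in the individual variables.

\begin{lemma}\label{l:wegner}
Let $J\subset\Z$ be finite. Let $Z(v)$, $v\in\C^J$, be an entire $q\times q$ matrix function which is unitary for real $v$ and has norm at most $C_0$ when $\max_j|\Im v_j|\le2\Gamma$. Suppose that
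\[
Z(v+\xi(1,\dots,1))=e^{-i\kappa T\xi}Z(v)
\]
with an integer $\kappa\neq0$. Then, for every arc $I$ of the unit circle of length $\delta\le1$,
\[
\PP\big(\sigma(Z(V|_J))\cap I\ne\emptyset\big)\le Cq|J|\sqrt\delta ,
\]
where $C$ also depends on $C_0$.
\end{lemma}

\begin{proof}
Outside a null set of $v\in\R^J$, the eigenvalues $e^{i\theta_k(v)}$ have locally constant multiplicities and are locally analytic. There $\sum_j\partial_j\theta_k=-\kappa T$. The probability is therefore at most
\[
\frac1T\sum_{j\in J}\E\sum_k\mathbf 1_I(e^{i\theta_k})\,|\partial_j\theta_k| .
\]
Fix all variables but $v_j$. By Rellich's theorem the $\theta_k$ may be chosen analytic in $v_j\in\R$. A change of variables gives
\[
\int_{-\Gamma}^{\Gamma}\sum_k\mathbf 1_I(e^{i\theta_k})|\partial_j\theta_k|\,\dd v_j\le\int_I\#(\mu)\,|\dd\mu| ,
\]
where $\#(\mu)$ is the number of zeros of $v_j\mapsto\det(Z-\mu)$ in $|v_j|\le\Gamma$, counted with multiplicity. Let $\mu_1,\dots,\mu_q$ be the eigenvalues at $v_j=0$. Jensen's formula on the circle $|v_j|=2\Gamma$ yields
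\[
\#(\mu)\log2\le q\log(1+C_0)-\sum_k\log|\mu_k-\mu| .
\]
The integral over $I$ is thus at most $Cq\delta\log(2/\delta)\le Cq\sqrt\delta$. Since $\rho_j\le\Gamma$, the lemma follows.
\end{proof}

Suppose all configurations in $\CD$ have the same number $\kappa\ge1$ of particles in $J$. Taking $Z=U_\CD(T,0)$, we obtain
\begin{equation}\label{eq:wegner}
\PP\big(\|G_\CD\|\ge u\ \big|\ V_n,\ n\notin J\big)\le C|\CD||J|\,u^{-1/2}.
\end{equation}
This remains true if some interaction terms are omitted. We may always take for $J$ the set of all sites occurring in $\CD$. In particular, for fixed $E$ every $G_\CD$ exists almost surely.

The next lemma adapts \cite[Theorem~2.1]{AW}. It uses the weak-$L^1$ bound of \cite[Lemma~3.1]{AENSS}: if $B$ is self-adjoint and $S_1,S_2$ are Hilbert--Schmidt, then
\begin{equation}\label{eq:weak}
\mathrm{Leb}\{\xi\in\R:\|S_1(B+\xi+i0)^{-1}S_2\|_2>u\}\le C\|S_1\|_2\|S_2\|_2\,u^{-1}
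\end{equation}
with an absolute constant $C$.

\begin{lemma}\label{l:frac}
Let $0<s\le3/4$ and $x,y\in\CD$.
\begin{itemize}
\item[(a)] Let $i\in x$ and $j\in y$ be sites. Let $S_1,S_2$ be Hilbert--Schmidt operators in $\fh$ depending only on the $V_n$ with $n\ne i,j$. Then
\[
\E\big(\|S_1G_\CD(x,y)S_2\|_2^s\ \big|\ V_n,\ n\ne i,j\big)\le C\|S_1\|_2^s\|S_2\|_2^s .
\]
\item[(b)] $\E\|G_\CD(x,y)\|_2^s\le C$, and $\E\|G_\CD(x,y)-P_RG_\CD(x,y)P_R\|_2^s\le CR^{-s/2}$ for $R\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Suppose $i\ne j$. We use the variables $\xi=V_i$ and $\xi'=V_j-V_i\in[-2\Gamma,2\Gamma]$, whose joint density is at most $\Gamma^2$. With everything but $\xi$ fixed, $K_\CD-E=A+\xi D$, where $D=\hat n_i+\hat n_j$. Almost surely there is $\xi_0$ for which this operator is invertible. Then $X=D^{1/2}(A+\xi_0D)^{-1}D^{1/2}$ is compact and self-adjoint. For all but countably many $\xi$,
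\[
D^{1/2}(A+\xi D)^{-1}D^{1/2}=X(1+(\xi-\xi_0)X)^{-1}=P(B+\xi)^{-1}P .
\]
Here $P$ projects onto $(\ker X)^\perp$, and $B=X^{-1}-\xi_0$ on that subspace. Since $D(x),D(y)\ge1$, the bound \eqref{eq:weak} shows that $\|S_1G_\CD(x,y)S_2\|_2>u$ has conditional probability at most $C\|S_1\|_2\|S_2\|_2/u$. This proves (a). If $i=j$, use $D=\hat n_i$.

(b) Put $G_0=(-i\partial_t-E-i)^{-1}$ and $W=H_\CD+i$. As operators in $\fh$, we have $\|G_0\|_2\le C$ and $\|(1-P_R)G_0\|_2\le CR^{-1/2}$. Now
\[
G_\CD=G_0-G_0WG_0+G_0WG_\CD WG_0 .
\]
Each entry of $W$ is multiplication by a bounded deterministic function of $t$, plus a bounded random scalar. So the $(x,y)$ entry of the last term is a combination, with bounded coefficients, of at most $C$ operators $G_0f\,G_\CD(x',y')f'G_0$ with deterministic bounded functions $f,f'$. Apply (a) to each of them, with or without a factor $1-P_R$ on one side. The first two terms are bounded deterministically.
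\end{proof}

Let $X_1,X_2$ be the Hilbert--Schmidt norms of any two Green function entries. By Lemma~\ref{l:frac}(b) and two applications of the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:prod}
\E(X_1X_2)^{1/4}\le C\big(\E X_1^{1/2}\big)^{1/2}\le C\big(\E X_1^{1/4}\big)^{1/4}.
\end{equation}

Finally, we need a form of spectral averaging; compare \cite{CH}. If $A=K_\CD-E-i\Theta$ is invertible and $\Theta\ge0$ is bounded, then
\begin{equation}\label{eq:ward}
\Im A^{-1}=A^{-1}\Theta(A^{-1})^*=(A^{-1})^*\Theta A^{-1}.
\end{equation}

\begin{lemma}\label{l:avg}
Let $\Theta\ge\varepsilon>0$ be bounded and independent of $V_j$. Let $\vb$ be a unit vector in $\delta_z\otimes\fh$, where $j\in z$, and put $f=\langle\vb,A^{-1}\vb\rangle$. Then $\int_\R\Im f\,\dd V_j\le\pi$. If $\Theta\ge M\hat n_j$, then $|f|\le1/M$.
\end{lemma}

\begin{proof}
If $\Theta\ge M\hat n_j$, then \eqref{eq:ward} gives $\Im f\ge M\|\hat n_j^{1/2}A^{-1}\vb\|^2\ge M|f|^2$. This is the second claim. As a function of $-V_j$, $f$ is analytic near the closed upper half-plane and has nonnegative imaginary part there. By the second claim, $|f|\le1/|\Im V_j|$. So $f$ is the Borel transform of a positive measure of mass at most one, and the first claim follows.
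\end{proof}

\section{Estimating Green Functions at Split Configurations}\label{s:split}

We shall prove the following statement by induction.

\medskip
\noindent$(\mathrm Q_N)$ \emph{There are $C,c>0$ and $\zeta\in(0,1]$, with $\zeta=1$ if $N=1$ or the interaction is short range, such that
\[
\E\,Q_\CD(x,y)\le Ce^{-cr^\zeta}
\]
whenever $x,y\in\Lambda^N$, $0\le r\le d(x,y)$, and $\CR(x,r)\cup\CR(y,r)\subset\CD\subset\Lambda^N$.}
\medskip

From here until $(\mathrm Q_N)$ is established in Section~\ref{s:loc}, we fix $N$ and assume $(\mathrm Q_n)$ for all $n<N$, with a common exponent $\zeta_0$. For $N=1$ nothing is assumed.

\begin{prop}\label{p:split}
There is $\zeta\in(0,1]$, equal to $1$ if $N=1$ or the interaction is short range, such that
\[
g_\Lambda(x,y)\le Ce^{-cr^\zeta},\qquad r=\min\big\{|x-y|,\ \max(\diam x,\diam y)\big\}.
\]
\end{prop}

\begin{proof}
By Lemma~\ref{l:frac}(b) we may assume that $r$ is large, so that $N\ge2$. By symmetry we may assume $\diam x\ge r$. Then the labels $\{1,\dots,N\}$ split into nonempty sets $A,B$ with $|x_i-x_k|\ge r/N$ for all $i\in A$, $k\in B$.

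We will choose a large integer $m$, and we call an event \emph{likely} if it fails with probability at most $Ce^{-cm^{\zeta_0}}$. Put $\psi(z)=G_\Lambda(z,y)$. We will show that
\begin{equation}\label{eq:likely}
\|\psi(x)\|_2\le Ce^{-cm}\quad\text{is likely.}
\end{equation}
By Lemma~\ref{l:frac}(b) and the Cauchy--Schwarz inequality, this gives $g_\Lambda(x,y)\le Ce^{-cm^{\zeta_0}}$.

\smallskip\noindent\textbf{Step 1: a local estimate.}
For $z\in\Lambda^N$, let $I_i$ be the maximal subinterval of $\Lambda\cap\bigcup_k[z_k-m,z_k+m]$ containing $z_i$, and put $\CB(z,m)=\prod_iI_i$. Let $\partial\CB(z,m)$ consist of both endpoints of all nearest-neighbor edges of $\Lambda^N$ leaving this box. Write
\[
\eta_z(z')=\max_i\dist(z_i',\{z_1,\dots,z_N\}).
\]
Then
\begin{equation}\label{eq:box}
\CB(z,m)\cup\partial\CB(z,m)\subset\CR(z,3Nm),\qquad \eta_z\in\{m,m+1\}\ \text{ on }\partial\CB(z,m).
\end{equation}

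The ball $\CR=\CR(z,4Nm)$ is a product $\CR_A\times\CR_B$. Let $W$ be the interaction between the groups $A$ and $B$, and let $\varepsilon(z)=\sup|W|$, taken over $\CR$ and all $t$. Put $G^0_z=(K_\CR-W-E)^{-1}$. The operator $K_\CR-W$ has product Floquet modes, so \eqref{eq:GQ} gives
\[
\sum_{z'\in\partial\CB(z,m)}\|G_z^0(z,z')\|\le\|G_z^0\|\,q(z),\qquad
q(z)=\sum_{z'\in\partial\CB(z,m)}Q_{\CR_A}(z_A,z_A')\,Q_{\CR_B}(z_B,z_B').
\]
By \eqref{eq:box}, each $z'$ in this sum has $d(z_A,z'_A)\ge m$ or $d(z_B,z_B')\ge m$, and $\CR(z',m)\subset\CR$. The induction hypothesis and \eqref{eq:UQ} yield
\begin{equation}\label{eq:q}
\E\,q(z)\le Ce^{-cm^{\zeta_0}}.
\end{equation}
Suppose $y\notin\CR$, and let $\chi$ be the indicator of $\CB(z,m)$. By \eqref{eq:cut}, we have $\chi\psi=G_z^0([H_\Lambda,\chi]\psi-W\chi\psi)$. Therefore
\begin{equation}\label{eq:local}
\|\psi(z)\|_2\le C\|G_z^0\|\big(q(z)+m^N\varepsilon(z)\big)\max_{z'\in\CR(z,4Nm)}\|\psi(z')\|_2 .
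\end{equation}

\smallskip\noindent\textbf{Step 2: short-range interactions.}
Here $\zeta_0=1$. Take $m=\lfloor r/(16N^2)\rfloor$. Then $y\notin\CR(x,4Nm)$, and in this ball the two groups stay at distance at least $r/(2N)$. So $\varepsilon(x)\le Ce^{-cm}$. For small $a>0$, the bounds
\[
q(x)+m^N\varepsilon(x)\le e^{-3am},\qquad\|G_x^0\|\le e^{am},\qquad\max_{\CR(x,4Nm)}\|\psi\|_2\le e^{am}
\]
are likely, by \eqref{eq:q}, \eqref{eq:wegner} and Lemma~\ref{l:frac}(b), respectively. Now \eqref{eq:local} gives \eqref{eq:likely}, and the proposition follows with $\zeta=1$.

\smallskip\noindent\textbf{Step 3: power-law interactions.}
Now $\varepsilon(z)$ is only polynomially small, and so is the probability that \eqref{eq:local} fails to contract. We therefore surround $x$ by many layers, each of which involves fresh random variables. One good layer will be enough.

We may assume $\beta\le1$. Take $m=\lfloor r^{\beta/(40N)}\rfloor$ and $\CR^*=\CR(x,4Nm^4)$. For $z\in\CR^*$ we have $y\notin\CR(z,4Nm)$ and $\varepsilon(z)\le Cr^{-\beta}$. For $1\le k<m$, put
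\[
\CL_k=\{z\in\CR^*:|\eta_x(z)-km^3|\le m^3/3\}.
\]
Call $\CL_k$ \emph{resonant} if $\|G_z^0\|>r^{\beta/2}$ for some $z\in\CL_k$. For $k\ge0$, let $\CF_k$ be the $\sigma$-algebra generated by the $V_n$ with $\dist(n,\{x_1,\dots,x_N\})\le(k+\frac12)m^3$. Since $m$ is large, the event that $\CL_k$ is resonant belongs to $\CF_k$.

Each $z\in\CL_k$ has a particle at distance at least $(k-\frac13)m^3$ from all particles of $x$. Let $J$ be the set of sites in the connected component of $\bigcup_i[z_i-4Nm,z_i+4Nm]$ containing that particle. Its diameter is at most $8N^2m$, so none of its sites is among those generating $\CF_{k-1}$. The number of particles in $J$ is a positive constant on $\CR(z,4Nm)$. Applying \eqref{eq:wegner} and summing over $z$, we get
\[
\PP(\CL_k\text{ is resonant}\mid\CF_{k-1})\le Cm^{5N+1}r^{-\beta/4}\le\tfrac12 .
\]
So all layers are resonant with probability at most $2^{1-m}$.

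Together with \eqref{eq:q}, \eqref{eq:wegner} and Lemma~\ref{l:frac}(b), this shows that the following are likely to hold simultaneously:
\begin{itemize}
\item some layer $\CL_k$ is not resonant;
\item $q(z)\le r^{-\beta}$ and $\|\psi(z)\|_2\le2^{m/4}$ for all $z\in\CR^*$;
\item $\|G_{\CB(x,km^3)}\|\le2^{m/4}$ for all $1\le k<m$.
\end{itemize}
On the nonresonant layer $\CL_k$, the factor in front of the maximum in \eqref{eq:local} is at most $Cm^Nr^{-\beta/2}\le\frac12$. Start at any $z'\in\partial\CB(x,km^3)$ and apply \eqref{eq:local} $m$ times. The total displacement is at most $4Nm^2$, so by \eqref{eq:box} we never leave $\CL_k$. Hence $\|\psi(z')\|_2\le2^{-3m/4}$.

Finally, \eqref{eq:cut} with $\CB=\CD=\CB(x,km^3)$ gives $\|\psi(x)\|_2\le Cm^{4N}2^{-m/2}$. This is \eqref{eq:likely}, and the proposition follows with $\zeta=\beta\zeta_0/(40N)$.
\end{proof}

From now on, $\zeta$ is the exponent of Proposition~\ref{p:split}. Since $\diam z\le\diam x+2|x-z|$, the proposition implies
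\begin{equation}\label{eq:tail}
g_\Lambda(x,z)\le C_{R_0}e^{-c(\diam z)^\zeta}\qquad\text{if }\diam x\le R_0 .
\end{equation}
We will also use that there are at most $C(1+r)^N$ configurations of diameter at most $r$ with a prescribed value of $z^+$, or of $z^-$.

\section{Continuation to an Infinite Barrier}\label{s:barrier}

The goal of this section is the following qualitative statement.

\begin{prop}\label{p:soft}
For all $R_0,\epsilon>0$ there is $n$, depending only on $R_0,\epsilon,\Gamma,T,\beta,N$, such that $g_\Lambda(x,y)\le\epsilon$ whenever $\diam x\le R_0$ and $y^+>x^++2n$.
\end{prop}

The hypotheses (H1)--(H3) are invariant under translations, so we may assume $x^+=0$ and $\Lambda\supset[0,2n]$. Put $\Lambda_j=\Lambda\cap(-\infty,j)$. Given $R\ge1$, let
\[
\CY=\{\delta_z\otimes e_l:\ z\in\Lambda^N,\ 0<z^+\le2n,\ \diam z\le R,\ |l|\le R\}.
\]
For $\vb=\delta_z\otimes e_l$ we write $\vb^+=z^+$. Each value of $\vb^+$ occurs at most $C_R$ times in $\CY$.

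\begin{lemma}\label{l:key}
Let $\va=\delta_x\otimes e_l$ for some $l$. For fixed $R_0$ and $R$,
\[
\frac1{n\log n}\sum_{j=n+1}^{2n}\ \sum_{\vb\in\CY,\ \vb^+<j}\frac{\E\min\big(1,|\langle\vb,G_{\Lambda_j}\va\rangle|^2\big)}{j-\vb^+}\longrightarrow0\qquad(n\to\infty).
\]
The convergence is uniform in $\Lambda,E,x,l$, and over all models obeying {\rm(H1)--(H3)} with the given constants.
\end{lemma}

\begin{proof}
In this proof constants may depend on $R_0$ and $R$. Let $s$ be uniformly distributed on $\bigcup_{j=n+1}^{2n}[j-\frac23,j-\frac13]$, independently of $V$, and put $j=\lceil s\rceil$. We write $\widehat\E$ for the average over $s$ and $V$. For a bounded operator $X$, define
\[
\Phi[X]=\sum_{\vb\in\CY}\frac{\langle\va,X\vb\rangle\langle\vb,X\va\rangle}{s-\vb^+},
\qquad
\Psi[X]=\sum_{\vb\in\CY}\frac{\Im\langle\vb,X\vb\rangle}{|s-\vb^+|}.
\]
Let $P_\va$ be the projection onto $\va$. For $\Im v\le0$ and $\varepsilon\ge0$, put
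\[
X_\varepsilon(v)=\big(K_\Lambda|_{V_j=v}-E-iP_\va-i\varepsilon\big)^{-1},
\qquad
X_\infty=(K_{\Lambda_j}-E-iP_\va)^{-1},
\]
where $X_\infty$ is extended by zero.

The operators $X_0(V_j)$ and $X_\infty$ exist almost surely. Indeed, let $G$ be a bounded self-adjoint resolvent and $\gamma=\langle\va,G\va\rangle\in\R$. Then $X=(G^{-1}-iP_\va)^{-1}$ exists, and
\begin{equation}\label{eq:rankone}
X\va=\frac{G\va}{1-i\gamma},\qquad X^*\va=\frac{G\va}{1+i\gamma},\qquad
\langle\va,X\vb\rangle\langle\vb,X\va\rangle=\frac{|\langle\vb,G\va\rangle|^2}{(1-i\gamma)^2}.
\end{equation}
For $M\ge1$, the operator $X_M:=X_0(-iM)$ also exists almost surely. To see this, note that the operator to be inverted has compact resolvent, and that any vector in its kernel is annihilated by $\hat n_j$ and $P_\va$. Such a vector lies in $\ker(K_\CD-E)$ with $\CD=(\Lambda\setminus\{j\})^N$, which is almost surely trivial.

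For each of these operators $X$, the identity \eqref{eq:ward} gives
\begin{equation}\label{eq:port}
|\langle\va,X\vb\rangle|^2\le\Im\langle\vb,X\vb\rangle,\qquad|\langle\vb,X\va\rangle|^2\le\Im\langle\vb,X\vb\rangle .
\end{equation}
Lemma~\ref{l:avg} shows that $\E\Im\langle\vb,X_\varepsilon(v)\vb\rangle\le C$ in each of the following cases:
\begin{itemize}
\item $v=V_j$;
\item $v$ is an independent random variable with the Cauchy density $p_M(v)=\frac{M}{\pi(v^2+M^2)}$;
\item $v=-iM$.
\end{itemize}
In the last case, with $\vb=\delta_z\otimes e_{l'}$, we use the second claim of the lemma if $j\in z$ and the first claim otherwise. By Fatou's lemma the bound extends to $\varepsilon=0$, and it holds for $X_\infty$ in the same way. In all these cases,
\begin{equation}\label{eq:log}
\widehat\E|\Phi[X]|\le\widehat\E\,\Psi[X]\le C\log n ,
\end{equation}
with $C$ independent of $M$ and $\varepsilon$.

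\smallskip\noindent\textbf{Step 1: cancellation for the true potential.}
Let $X=X_0(V_j)$, which does not depend on $j$. By \eqref{eq:rankone}, all numerators in $\Phi[X]$ have the same phase. The sum $\mu$ of their absolute values satisfies $\E\mu\le Cn$, by \eqref{eq:port}. Boole's identity \cite{Bo} states that, for $m_k\ge0$ and $t_k\in\R$,
\[
\mathrm{Leb}\Big\{s\in\R:\Big|\sum_k\frac{m_k}{s-t_k}\Big|>u\Big\}=\frac2u\sum_km_k .
\]
Hence $\int_n^{2n}|\Phi[X]|^{1/2}\dd s\le\int_0^\infty\min(n,2\mu u^{-2})\,\dd u\le C\sqrt{\mu n}$. It follows that
\begin{equation}\label{eq:boole}
\widehat\E\,|\Phi[X_0(V_j)]|^{1/2}\le C .
\end{equation}

\smallskip\noindent\textbf{Step 2: continuation to $v=-iM$.}
Fix $\varepsilon>0$, $s$, and all potential values other than $V_j$. The function $F(v)=\Phi[X_\varepsilon(v)]$ is bounded and analytic on the closed lower half-plane. Therefore
\[
\log|F(-iM)|\le\int\log|F(v)|\,p_M(v)\,\dd v .
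\]
By (H1), there is $\theta=\theta(M,\Gamma)\in(0,\frac12]$ with $p_M\ge\theta\rho_j$. So $p_M=\theta\rho_j+(1-\theta)\tilde\rho$ for a probability density $\tilde\rho\le2p_M$. Jensen's inequality gives
\[
|F(-iM)|^{1/2}\le\Big(\int|F|^{1/2}\rho_j\Big)^{\theta}\Big(2\int|F|^{1/2}p_M\Big)^{1-\theta}.
\]
Apply $\widehat\E$, H\"older's inequality and \eqref{eq:log} to get
\[
\widehat\E\,|\Phi[X_\varepsilon(-iM)]|^{1/2}\le C\Big(\widehat\E\,|\Phi[X_\varepsilon(V_j)]|^{1/2}\Big)^\theta(\log n)^{(1-\theta)/2}.
\]
Let $\varepsilon\to0$. The integrands are uniformly integrable by \eqref{eq:log}, so \eqref{eq:boole} yields
\begin{equation}\label{eq:twoconst}
\widehat\E\,\big|\Phi[X_M]/\log n\big|^{1/2}\le C(\log n)^{-\theta/2}.
\end{equation}

\smallskip\noindent\textbf{Step 3: from $-iM$ to $\infty$.}
We have $X_M^{-1}X_\infty\va=\va+\varphi$, where $\varphi$ comes from hopping onto the site $j$. It is supported on configurations with $\hat n_j=1$. By \eqref{eq:rankone},
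\[
\|\varphi\|\le CY,\qquad Y=\sum_{z\in\Lambda_j^N,\ z^+=j-1}\|G_{\Lambda_j}(z,x)\|_2 .
\]
By \eqref{eq:tail}, $\E Y^{1/4}\le C$. Now $(X_\infty-X_M)\va=X_M\varphi$, so \eqref{eq:ward} gives
\[
|\langle\vb,(X_\infty-X_M)\va\rangle|^2\le\|\varphi\|^2\,\|\hat n_j^{1/2}X_M^*\vb\|^2\le\frac{CY^2}{M}\Im\langle\vb,X_M\vb\rangle .
\]
The same argument for the adjoints gives the same bound for $|\langle\va,(X_\infty-X_M)\vb\rangle|^2$. Combining these bounds with \eqref{eq:port}, we find
\[
|\Phi[X_\infty]-\Phi[X_M]|\le CM^{-1/2}\,Y\big(\Psi[X_M]+\Psi[X_\infty]\big).
\]
The Cauchy--Schwarz inequality, \eqref{eq:log} and \eqref{eq:twoconst} now give
\begin{equation}\label{eq:small}
\widehat\E\,\big|\Phi[X_\infty]/\log n\big|^{1/8}\le CM^{-1/16}+C(\log n)^{-\theta/8}.
\end{equation}
Letting first $n$ and then $M$ tend to infinity, we see that the left side tends to zero.

\smallskip\noindent\textbf{Step 4: no cancellation at the barrier.}
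Only terms with $\vb^+<j$ contribute to $\Phi[X_\infty]$, and for them $0<s-\vb^+\le j-\vb^+$. Put $\gamma=\langle\va,G_{\Lambda_j}\va\rangle$. By \eqref{eq:rankone},
\[
S:=\frac1{\log n}\sum_{\vb\in\CY,\ \vb^+<j}\frac{\min(1,|\langle\vb,G_{\Lambda_j}\va\rangle|^2)}{j-\vb^+}\le(1+\gamma^2)\frac{|\Phi[X_\infty]|}{\log n}.
\]
We have $S\le C$, and $\E(1+\gamma^2)^{1/8}\le C$ by Lemma~\ref{l:frac}(b). Consequently,
\[
\widehat\E S\le C\,\widehat\E S^{1/16}\le C\Big(\widehat\E\,\big|\Phi[X_\infty]/\log n\big|^{1/8}\Big)^{1/2},
\]
which tends to zero by \eqref{eq:small}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:soft}]
Fix $R$ and put
\[
\epsilon(j,k)=\sum_{|l|\le R}\ \sum_{\vb\in\CY,\ \vb^+=k}\E\min\big(1,|\langle\vb,G_{\Lambda_j}\,\delta_x\otimes e_l\rangle|^2\big).
\]
For $n<j\le2n$ we have
\[
\sum_{k=1}^{j-2}\frac{\epsilon(j,k)+\epsilon(j,k+1)}{j-k}\le2\sum_{k=1}^{j-1}\frac{\epsilon(j,k)}{j-k},
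\qquad
\sum_{k=1}^{j-2}\frac1{j-k}\ge c\log n .
\]
By Lemma~\ref{l:key}, there are therefore $j\le2n$ and $1\le k\le j-2$ with $\epsilon(j,k)+\epsilon(j,k+1)=o(1)$. Here and below, $o(1)$ refers to $n\to\infty$ with $R$ fixed.

The matrix elements in these two sums tend to zero in probability and have bounded moments of order $1/2$. So their moments of order $1/4$ tend to zero. By Lemma~\ref{l:frac}(b),
\begin{equation}\label{eq:shell}
g_{\Lambda_j}(x,z)\le CR^{-1/8}+o(1)\qquad\text{if }z^+\in\{k,k+1\},\ \diam z\le R .
\end{equation}
Apply \eqref{eq:cut} to $\psi=G_\Lambda(\cdot,y)$, with $\CD=\Lambda_j^N$ and $\CB=\{z\in\Lambda^N:z^+\le k\}$. Note that $x\in\CB$ and $y\notin\CB$. With \eqref{eq:prod}, we get
\[
g_\Lambda(x,y)\le C\sum_{z^+\in\{k,k+1\}}g_{\Lambda_j}(x,z)^{1/4}.
\]
By \eqref{eq:shell} and \eqref{eq:tail}, the right side is at most
\[
C_{R_0}\sum_{r\le R}(1+r)^N\min\big(R^{-1/32},e^{-cr^\zeta}\big)+C_{R_0}\sum_{r>R}(1+r)^Ne^{-cr^\zeta}+o(1).
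\]
The two sums tend to zero as $R\to\infty$. It remains to choose first $R$ and then $n$ large.
\end{proof}

\section{Quantitative Decay of the Green Function}\label{s:boot}

We now improve Proposition~\ref{p:soft} by a rescaling argument of the kind used in \cite{ASFH,AW}.

\begin{theorem}\label{t:green}
We have $g_\Lambda(x,y)\le Ce^{-c|x-y|^\zeta}$ for all $\Lambda$, all $x,y\in\Lambda^N$, and all $E\in[0,\nu]$.
\end{theorem}

Call a pair $(x,y)$ \emph{$L$-admissible} if $\min(\diam x,\diam y)\le L/4$ and the set of all their $2N$ particle positions has diameter $D\ge L$. For such a pair, $D\le L/4+2|x-y|$. So $|x-y|\ge\frac38D\ge\frac38\max(\diam x,\diam y)$, and Proposition~\ref{p:split} gives
\begin{equation}\label{eq:adm}
g_\Lambda(x,y)\le Ce^{-c\max(\diam x,\diam y)^\zeta}.
\end{equation}
Let $\alpha(L)$ be the supremum of $g_\Lambda(x,y)$ over all $\Lambda$, $E$, and $L$-admissible pairs. If one of the two diameters exceeds $R_0$, we use \eqref{eq:adm}. Otherwise $|y^+-x^+|\ge L-R_0$, and we use Proposition~\ref{p:soft}. This shows that
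\begin{equation}\label{eq:alpha0}
\lim_{L\to\infty}\alpha(L)=0 .
\end{equation}

\begin{lemma}\label{l:rescale}
There are $A\ge1$ and $a>0$ such that, if $\alpha(L)\le e^{-u}$ with $u\ge1$, then
\[
\alpha(2L+2)\le Au^Ae^{-2u}+Ae^{-aL^\zeta}.
\]
\end{lemma}

\begin{proof}
Let $(x,y)$ be $(2L+2)$-admissible. By \eqref{eq:adm}, we may assume that both diameters are at most $L/4$. By symmetry we may then assume $y^+-x^-\ge2L+2$. Put
\[
j=x^-+L+1,\qquad\Lambda_-=\Lambda\cap(-\infty,j),\qquad\Lambda_+=\Lambda\cap(j,\infty).
\]
Then $x\in\Lambda_-^N$ and $y\in\Lambda_+^N$. The identity \eqref{eq:res} and its adjoint give
\[
G_\Lambda(x,y)=\sum G_{\Lambda_-}(x,z)H(z,z')\,G_\Lambda(z',q')\,H(q',q)G_{\Lambda_+}(q,y).
\]
The sum runs over $z^+=j-1$ and $q^-=j+1$, and over their neighbors $z'$ and $q'$ containing the site $j$.

The outer factors do not depend on $V_j$, and they are independent of each other. Lemma~\ref{l:frac}(a) therefore yields
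\[
g_\Lambda(x,y)\le C\sum_{z^+=j-1}g_{\Lambda_-}(x,z)\sum_{q^-=j+1}g_{\Lambda_+}(q,y).
\]
All pairs $(x,z)$ and $(q,y)$ here are $L$-admissible. We bound the terms in which $z$ or $q$ has diameter at most $Cu^{1/\zeta}$ by $e^{-u}$, and the other terms by \eqref{eq:adm}. Each of the two sums is then at most $Cu^{N/\zeta}e^{-u}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:green}]
Put $u_k=2^{\zeta k}+B(k+B)$. Then
\[
2u_k-u_{k+1}\ge B(k+B-1),\qquad\log u_k\le k+\log(1+B+B^2).
\]
So we may fix $B$ large enough that $Au_k^Ae^{-2u_k}\le\frac12e^{-u_{k+1}}$ for all $k\ge0$.

Let $L_{k+1}=2L_k+2$, so that $2^kL_0\le L_k\le2^k(L_0+2)$. By \eqref{eq:alpha0}, we may take $L_0$ so large that $\alpha(L_0)\le e^{-u_0}$ and $Ae^{-aL_k^\zeta}\le\frac12e^{-u_{k+1}}$ for all $k$. By Lemma~\ref{l:rescale} and induction,
\[
\alpha(L_k)\le e^{-u_k}\le e^{-cL_k^\zeta}.
\]
Suppose $L_k\le|x-y|<L_{k+1}$. Either $(x,y)$ is $L_k$-admissible, or Proposition~\ref{p:split} applies with $r\ge L_k/4$. In both cases the claim follows. For $|x-y|<L_0$, use Lemma~\ref{l:frac}(b).
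\end{proof}

\section{Proof of Spectral and Dynamical Localization}\label{s:loc}

It remains to pass from a fixed quasi-energy to all quasi-energies at once, that is, to eliminate double resonances. The passage follows the idea of \cite{ETV}. The way in which the two balls are separated is that of \cite{CS2}.

\begin{proof}[Proof of $(\mathrm Q_N)$]
By \eqref{eq:UQ} we may assume that $r$ is large. Put $m=\lfloor r/(5N)\rfloor$ and $\CR_x=\CR(x,m)$, and let
\[
F_x(E)=\max_{|z-x|=m}\|G_{\CR_x}(x,z)\| ,
\]
with $\max\emptyset=0$. Define $\CR_y$ and $F_y$ in the same way. Solve \eqref{eq:res}, with $\CD=\CR_x$ and $\CD'=\Lambda^N$, for $G_{\CR_x}(x,z)$. Then \eqref{eq:prod} and Theorem~\ref{t:green} give $\E F_x(E)^{1/4}\le Ce^{-5am^\zeta}$ for some $a>0$, and likewise for $F_y$.

Put $\delta=e^{-am^\zeta}$. By Markov's inequality, with probability at least $1-C\sqrt\delta$,
\begin{equation}\label{eq:grid}
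F_x(E)\le\delta\ \text{ and }\ F_y(E)\le\delta\qquad\text{for all }E\in\delta^4\Z\cap[0,\nu].
\end{equation}

Next, consider the union of the $2N$ real intervals $[x_i-m,x_i+m]$ and $[y_i-m,y_i+m]$. Its components have length at most $4Nm<d(x,y)$. So some component contains different numbers $\kappa_x\ne\kappa_y$ of particles of $x$ and of $y$. Let $J$ be its set of sites. Every configuration in $\CR_x$ has $\kappa_x$ particles in $J$, and every configuration in $\CR_y$ has $\kappa_y$. Lemma~\ref{l:wegner} thus applies to
\[
Z=U_{\CR_x}(T,0)\otimes U_{\CR_y}(T,0)^{-1},\qquad\kappa=\kappa_x-\kappa_y .
\]
It shows that, with probability at least $1-Cm^{2N+1}\sqrt\delta$,
\begin{equation}\label{eq:sep}
\dist\big(\sigma(K_{\CR_x}),\sigma(K_{\CR_y})\big)>2\delta .
\end{equation}

Assume \eqref{eq:grid} and \eqref{eq:sep}, and let $\phi_k$ be any system of Floquet modes for $\CD$. Let $I_x$ be the set of $k$ with $\dist(\lambda_k,\sigma(K_{\CR_x}))>\delta$, and define $I_y$ likewise. By \eqref{eq:sep}, every $k$ lies in $I_x\cup I_y$.

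For $k\in I_x$, comparison with the nearest grid point gives $F_x(\lambda_k)\le\delta+2\delta^2\le2\delta$. By \eqref{eq:cut},
\[
\|\phi_k(x)\|\le C\delta\sum_{z\in\CD,\ |z-x|=m+1}\|\phi_k(z)\| .
\]
Hence $\sum_{k\in I_x}\|\phi_k(x)\|^2\le C\delta^2m^{2N}$, and the same holds for $y$. By \eqref{eq:sob} and the Cauchy--Schwarz inequality, $Q_\CD(x,y)\le C(\delta m^N)^{1/2}$.

On the exceptional event we use $Q_\CD\le C$. Altogether, $\E Q_\CD(x,y)\le Cm^{2N+1}\sqrt\delta\le Ce^{-cr^\zeta}$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By $(\mathrm Q_N)$ with $\CD=\Lambda^N$ and \eqref{eq:UQ},
\begin{equation}\label{eq:finvol}
\E\sup_{t,s}|\langle\delta_x,U_\Lambda(t,s)\delta_y\rangle|\le Ce^{-c\,d(x,y)^\zeta}
\end{equation}
for every interval $\Lambda$. The Dyson series shows that $U_\Lambda(t,s)\to U(t,s)$ strongly as $\Lambda\uparrow\Z$. So Fatou's lemma gives \eqref{eq:main}.

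We have $d(x,y)\ge|y|-|x|$. After decreasing $c$, it follows that almost surely there is, for every $x$, a finite constant $C_x$ with
\begin{equation}\label{eq:as}
\sup_{k\in\Z}|\langle\delta_y,U(T,0)^k\delta_x\rangle|\le C_xe^{-c|y|^\zeta}\qquad\text{for all }y .
\end{equation}
The orbit of $\delta_x$ is therefore precompact. By Wiener's theorem, $\delta_x$ has no component in the continuous subspace of $U(T,0)$. Hence the spectrum is pure point.

The projection $P_\mu$ onto the eigenspace of $\mu$ is the strong limit of the Ces\`aro means of $(\bar\mu U(T,0))^k$. So the vectors $P_\mu\delta_x$ obey the bound in \eqref{eq:as}. They span the eigenspace, and the Gram--Schmidt procedure gives the required basis.
\end{proof}

\section{Slow Transport at Positive Density}\label{s:gas}

We prove Theorem~\ref{t:gas} by adding to $\CN$ a small local correction which makes it almost conserved; compare \cite{DRH}. We may assume $r_0\ge1$. Fix $k$ and put
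\[
n=2k+2,\qquad\tau=p^{-k-1},\qquad\ell=\lceil\log^2(1/p)\rceil,\qquad I=[-\ell,\ell],\qquad I^+=[-\ell-r_0,\ell+r_0].
\]
We assume that $p$ is small and $\Lambda\supset I^+$. Constants $C,c$ may now depend on $k$ and $r_0$.

Let $\bH_I(t)$ be the sum of the terms of $\bH(t)$ supported in $I$, and let $\bU_I$ be its propagator. Let $B(t)$ be the sum of the terms meeting both $I$ and its complement, and let $J(t)=i[\bH(t),\CN]$ be the current across $\{0,1\}$. Both $B(t)$ and $J(t)$ have norm at most $C$. Let $\Pi$ and $\Pi^+$ project onto the states with at most $n$ particles in $I$ and in $I^+$, respectively. Write
\[
\alpha_{s,t}(O)=\bU_I(t,s)^*\,O\,\bU_I(t,s).
\]

\begin{lemma}\label{l:cone}
There is a random variable $\varepsilon$ with $\E\varepsilon^2\le Ce^{-c\ell}$ such that
\[
\big\|[B(s),\alpha_{s,t}(J(t))]\,\Pi^+\big\|\le C\ell^n(1+|t-s|)\,\varepsilon\qquad\text{for all }s,t .
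\]
\end{lemma}

\begin{proof}
We work in the Fock space over $I^+$, with the occupation basis $e_X$. Put $g=\lfloor\ell/(20n)\rfloor$ and
\[
\varepsilon=\sum\sup_{t,s}|\langle e_X,\bU_I(t,s)e_Y\rangle| ,
\]
where the sum is over $X,Y\subset I$ with $|X|=|Y|\le n$ and $d(X,Y)>g$. There are at most $C\ell^{2n}$ terms, each at most one. So \eqref{eq:finvol}, with $\zeta=1$ and restricted to antisymmetric functions, gives $\E\varepsilon^2\le Ce^{-c\ell}$.

Fix $X\subset I^+$ with $|X|\le n$. There are sites $a_\pm$ with $\ell/4\le\pm a_\pm\le3\ell/4$ and $\dist(a_\pm,X)>3g$. For $i=1,2,3$, let $\Pi_i\le\Pi^+$ project onto the states with no particle within distance $ig$ of $a_+$ or $a_-$. These projections commute with $J(t)$ and $B(s)$. By the definition of $\varepsilon$,
\begin{equation}\label{eq:leak}
\|(1-\Pi_{i-1})\bU_I(t,s)\Pi_i\|\le\varepsilon,\qquad i=2,3 .
\end{equation}

Delete from $\bH_I$ the terms that connect $[a_-,a_+]$ to its complement. Call the result $\bH'$ and its propagator $\bU'$. Then $\|\bH_I-\bH'\|\le C$ and $(\bH_I-\bH')\Pi_1=0$. Duhamel's formula and \eqref{eq:leak} give
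\[
\|(\bU_I(t,s)-\bU'(t,s))\Pi_2\|\le C|t-s|\varepsilon\qquad\text{for all }s,t .
\]
Using this twice, together with \eqref{eq:leak} for $i=3$, we obtain
\[
\big\|\big(\alpha_{s,t}(J(t))-\bU'(s,t)J(t)\bU'(t,s)\big)\Pi_3\big\|\le C(1+|t-s|)\varepsilon .
\]
The operator $\bU'(s,t)J(t)\bU'(t,s)$ is even and supported in $[a_-,a_+]$, so it commutes with $B(s)$. Both $e_X$ and $B(s)e_X$ lie in the range of $\Pi_3$. Hence $\|[B(s),\alpha_{s,t}(J(t))]e_X\|\le C(1+|t-s|)\varepsilon$. It remains to sum over the at most $C\ell^n$ sets $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gas}]
The norm $\|O\|_p=\langle O^*O\rangle_p^{1/2}$ is invariant under the dynamics, and $\|O'O\|_p\le\|O'\|\|O\|_p$. With $\CN_I=\sum_{j=-\ell}^0\hat n_j$, define
\[
A(s)=\frac\Pi\tau\int_s^{s+\tau}\big(\alpha_{s,t}(\CN_I)-\CN_I\big)\dd t=\Pi\int_s^{s+\tau}\Big(1-\frac{t-s}\tau\Big)\alpha_{s,t}(J(t))\,\dd t .
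\]
The two expressions agree because $\partial_t\alpha_{s,t}(\CN_I)=\alpha_{s,t}(J(t))$.

The first expression shows that $\|A(s)\|\le n$ and that $A(s)$ vanishes when $I$ is empty. On the one-particle space of $I$, it gives
\[
\|A(s)\|_2^2\le2\sum_{i\le0<j}\sup_{t,t'}|\langle\delta_i,U_I(t,t')\delta_j\rangle|^2 .
\]
By \eqref{eq:finvol} with $N=1$, the right side has expectation at most a constant $C_1$ that does not depend on $k$. Two or more particles lie in $I$ with probability at most $(|I|p)^2$. Thus
\begin{equation}\label{eq:A}
\E\sup_s\|A(s)\|_p^2\le C_1p+C\ell^2p^2 .
\end{equation}

Since $\partial_s\alpha_{s,t}(O)=-i[\bH_I(s),\alpha_{s,t}(O)]$, the Heisenberg derivative of $\CN+A(s)$ is
\begin{align*}
D(s)&:=\partial_sA(s)+i[\bH(s),\CN+A(s)]\\
&=J(s)(1-\Pi)+\frac\Pi\tau\big(\alpha_{s,s+\tau}(\CN_I)-\CN_I\big)+i[B(s),A(s)] .
\end{align*}
We have $\|1-\Pi\|_p^2\le\|1-\Pi^+\|_p^2\le C(\ell p)^{n+1}$. The projection $\Pi^+$ commutes with $A(s)$ and $B(s)$, and $\Pi\Pi^+=\Pi^+$. So the second expression for $A(s)$ and Lemma~\ref{l:cone} give $\|[B(s),A(s)]\Pi^+\|\le C\ell^n\tau^2\varepsilon$. Altogether,
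\begin{equation}\label{eq:D}
\E\sup_s\|D(s)\|_p^2\le C\big((\ell p)^{n+1}+\tau^{-2}+\ell^{2n}\tau^4e^{-c\ell}\big)\le Cp^{2k+2}.
\end{equation}
Integration in time gives
\[
\|\CN(t)-\CN\|_p\le2\sup_s\|A(s)\|_p+|t|\sup_s\|D(s)\|_p .
\]
By \eqref{eq:A} and \eqref{eq:D}, the expectation in the theorem is at most $8C_1p+C\ell^2p^2$. This is at most $9C_1p$ when $p$ is small.
\end{proof}

\section{Delocalization for the Driven Bernoulli Model}\label{s:bern}

Step~2 in the proof of Lemma~\ref{l:key} uses that the values of $V_j$ fill a set of positive harmonic measure. When there are only two values, the drive can be tuned to compensate for both, in the manner of a composite pulse.

\begin{proof}[Proof of Theorem~\ref{t:bern}]
Consider two neighboring sites, joined by a real hopping $f(t)$ and decoupled from the rest. Up to a multiple of the identity, their Hamiltonian is $f(t)\sigma_1+\frac\Delta2\sigma_3$, where $\Delta\in\{0,\pm\lambda\}$ and $\sigma_1,\sigma_3$ are Pauli matrices.

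Choose $f_0>0$ so that $\Omega=(f_0^2+\lambda^2/4)^{1/2}$ satisfies $f_0/\Omega=\frac32-\frac1{\sqrt2}$. This is possible because the last number lies in $(0,1)$. Let $f$ take successively the values
\[
\frac\lambda2,\quad0,\quad\frac\lambda2,\quad f_0
\qquad\text{for the durations}\qquad
\frac\pi{\sqrt2\lambda},\quad\frac\pi\lambda,\quad\frac\pi{\sqrt2\lambda},\quad\frac\pi\Omega .
\]
For $\Delta=\lambda$, the four propagators are $-iS$, $-i\sigma_3$, $-iS$ and $-1$, where $S=(\sigma_1+\sigma_3)/\sqrt2$. Since $S\sigma_3S=\sigma_1$, their product is $\sigma_1$ up to a phase. The case $\Delta=-\lambda$ follows by conjugating with $\sigma_1$. For $\Delta=0$, the propagator is $\exp(-i\sigma_1\int f)=\exp(-\frac{3\pi i}2\sigma_1)=i\sigma_1$. So in every case the pulse exchanges the two sites, up to a phase.

Let $T$ be twice the length of the pulse. During the first half of each period, apply the pulse on all bonds $\{2n,2n+1\}$. During the second half, apply it on all bonds $\{2n-1,2n\}$. Set the remaining hoppings to zero. Then, up to phases,
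\[
U(T,0)\delta_{2n}=\delta_{2n+2},\qquad U(T,0)\delta_{2n+1}=\delta_{2n-1}.
\]
A diagonal unitary removes the phases. Hence $U(T,0)$ is unitarily equivalent to the direct sum of two bilateral shifts, and both claims follow.
\end{proof}

\end{document}
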